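\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cut}{\mathrm{cut}}

\title{A Spectral Analysis of Sparsest Cut, and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well cut problems can be approximated in polynomial time on a graph whose normalised Laplacian has few small eigenvalues. Our first result is that, for every $k$ and arbitrary demands, the Goemans--Linial relaxation of Sparsest Cut can be rounded within a factor of $O\big(\sqrt{\log(2k)/\lambda_{k+1}}\big)$. The dependence on $k$ is optimal: over graphs with $\lambda_{k+1}=\Omega(1)$, the worst integrality gap is $\Theta(\sqrt{\log k})$. Our second result gives the same ratio for Dasgupta's hierarchical clustering objective, where the earlier guarantee was polynomial in $k$ and required an eigen-gap, and the square of this ratio for Minimum Bisection and Multicut. Both results come from a structure theorem that bounds the $O(k)$-means cost of an arbitrary embedding of the vertices by its energy.
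\end{abstract}

\section{Introduction}\label{sec:intro}

Sparsest Cut is a central problem in graph partitioning, and a building block of many divide-and-conquer algorithms. Two guarantees for it are classical. For conductance, Cheeger's inequality gives the ratio $O(1/\sqrt{\lambda_2})$, where $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of the normalised Laplacian. For arbitrary demands, the Goemans--Linial semidefinite program gives the ratio $O(\sqrt{\log n})$ \cite{ARV,ALN,CNR}, and its integrality gap has this order \cite{NY}. Neither guarantee suits a large graph made of $k$ clusters, in which $\lambda_2$ is tiny but $\lambda_{k+1}$ is a constant. Such graphs are said to have \emph{threshold rank} at most $k$. One would like to know whether they are as easy as graphs with $k$ vertices, that is, whether $n$ can be replaced by $k$ in the known ratios without spending time exponential in $k$.

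We answer this question affirmatively with two results. The first is a rounding algorithm for the Goemans--Linial relaxation whose ratio is $O\big(\sqrt{\log(2k)/\lambda_{k+1}}\big)$ for every graph, every choice of demands and every $k$. The cases $k=1$ and $k=n-1$ are the two classical guarantees. Between them, our bound determines the worst integrality gap at threshold rank $k$ up to a constant factor. No gap between $\lambda_k$ and $\lambda_{k+1}$ is assumed, and the running time is a fixed polynomial.

Secondly, we show that the same replacement can be made for other problems. We obtain the same ratio for hierarchical clustering, and a version of R\"acke's tree decomposition \cite{Rac} of quality $O(\log(2k)/\lambda_{k+1})$, which applies to Minimum Bisection and Multicut. Table~\ref{tab} summarises the results. Our starting point is the structure theorem of Macgregor and Sun \cite{MS}, who saved a factor of $k$ in the analysis of spectral clustering by summing projection errors over a whole family of vectors. We apply their summation to a nonlinear image of an arbitrary embedding.

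\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
Problem & General graphs & Earlier, in terms of $k$ & This work\\
\midrule
Conductance & $\sqrt{\log n}$ & $\log^{5/4}k/\sqrt{\lambda}$ & $\sqrt{\log k/\lambda}$\\
Sparsest Cut, any demands & $\sqrt{\log n}$ & -- & $\sqrt{\log k/\lambda}$\\
Hierarchical clustering & $\sqrt{\log n}$ & $k^{22}/\lambda^{10}$, if $\lambda_k=O(k^{-12})$ & $\sqrt{\log k/\lambda}$\\
Minimum Bisection, Multicut & $\log n$ & -- & $\log k/\lambda$\\
\bottomrule
\end{tabular}
\caption{Polynomial-time approximation ratios up to constant factors, for $k\ge2$ and $\lambda=\lambda_{k+1}$. A dash means that we know of no earlier bound that is polylogarithmic in $k$.}\label{tab}
\end{table}

\paragraph{Related work.}
The work closest to our first result is by Oveis Gharan and Trevisan \cite{OGT}. For conductance, they cover most of an optimal vector solution by $O(k)$ balls, and obtain the ratio $O(\sqrt{\log k})$ when $\lambda_k$ exceeds the conductance by a factor of order $\log^{2.5}k$. Using Cheeger's inequality in the remaining case gives the first row of Table~\ref{tab}. Kwok et al.\ \cite{KLLOT} prove the ratio $O(k/\sqrt{\lambda_k})$ for spectral partitioning. Semidefinite hierarchies give constant ratios at low threshold rank, but take time exponential in $k$ \cite{BRS,GS11,GS13}. The polynomial-time ratios $O(k)$ and $O(\sqrt k)$ of \cite{DV,DHV} assume a lower bound on a generalised eigenvalue relative to the optimum, and are not comparable with ours. The recent higher-order Cheeger inequality of Li \cite{Li} and the cluster decompositions of Sun et al.\ \cite{SZZ} concern the different task of finding $k$ sets of low conductance.

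For hierarchical clustering \cite{Das}, the ratio $O(\sqrt{\log n})$ is due to \cite{CC,CKMM}. The bound in terms of $k$ in Table~\ref{tab} is by Manghiuc and Sun \cite{MaS}, and faster algorithms for constant $k$ appear in \cite{LMS}. For regular graphs consisting of $k$ expanders with small outer conductance, Kapralov et al.\ \cite{KKLMW} estimate the optimal cost within $O(\sqrt{\log k})$ in sublinear time. Our rounding relies on the random zero sets of Chang, Naor and Ren \cite{CNR}. Other borrowed ideas are credited where they are used.

\section{Preliminaries}

Throughout, $G=(V,E,w)$ is a connected graph with $n\ge2$ vertices, no loops and positive rational weights. We write $\deg(u)=\sum_v w_{uv}$ and $\vol(S)=\sum_{u\in S}\deg(u)$, and $w(S,T)$ is the weight of the edges between $S$ and $T$. The \emph{normalised Laplacian} $\mathcal N$ has ones on its diagonal and entries $-w_{uv}/\sqrt{\deg(u)\deg(v)}$ elsewhere. Its eigenvalues are $0=\lambda_1<\lambda_2\le\dots\le\lambda_n\le2$, with orthonormal eigenvectors $f_1,\dots,f_n$. We fix $1\le k<n$ and set
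\[
\alpha\triangleq\sqrt{\log(2k)/\lambda_{k+1}},
\]
so that $\log(2k)\le2\alpha^2$. Logarithms are natural, and $O(\cdot)$ hides universal constants only. Every algorithm below can be run for all $k$, keeping the best output. As usual, real arithmetic and semidefinite programs are carried out to polynomially many bits, and we suppress the rounding errors.

The \emph{energy} of a map $x:V\to\R^p$ and the \emph{weight} of a semimetric $d$ on $V$ are
\[
\En(x)\triangleq\sum_{\{u,v\}\in E}w_{uv}\norm{x_u-x_v}^2,
\qquad
W(d)\triangleq\sum_{\{u,v\}\in E}w_{uv}\,d(u,v).
\]
A semimetric satisfies the triangle inequality, but distinct points may be at distance zero. It has \emph{negative type} if $d(u,v)=\norm{x_u-x_v}^2$ for some $x$, and then $W(d)=\En(x)$. An example is the semimetric of a partition, which is $1$ between different parts and $0$ otherwise. For the partition $\{S,V\setminus S\}$ we denote it by $\delta_S$. We write $B(u,s)$ for closed balls, and use the convention $d(u,\emptyset)=0$.

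An \emph{explicit $\ell_1$ semimetric} is a nonnegative combination $\rho$ of polynomially many listed semimetrics $\delta_S$. If $a$ and $b$ are linear forms with nonnegative coefficients and $b(\rho)>0$, then some listed cut satisfies
\begin{equation}\label{eq:avg}
b(\delta_S)>0\quad\text{and}\quad a(\delta_S)/b(\delta_S)\le a(\rho)/b(\rho).
\end{equation}
We use the following two known results.

\begin{lemma}[\cite{LLR}]\label{lem:llr}
Given $F:V\to\R^n$, one can compute in polynomial time an explicit $\ell_1$ semimetric $\rho$ with $\norm{F_u-F_v}\le\rho(u,v)\le2\norm{F_u-F_v}$ for all $u,v$.
\end{lemma}

\begin{lemma}[\cite{CNR}]\label{lem:cnr}
There are universal constants $\beta,p>0$ and $\kappa>1$ with the following property. For every finite metric space of negative type and every $\tau>0$ there is a random subset $Z$ such that, whenever $d(u,v)\ge\tau$, with probability at least $p$ we have
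\[
v\in Z\qquad\text{and}\qquad
d(u,Z)\ge\frac{\beta\tau}{\sqrt{1+\log\big(|B(u,\kappa\beta\tau)|/|B(u,\beta\tau)|\big)}}.
\]
\end{lemma}

Lemma~\ref{lem:cnr} is proved in \cite{CNR} for all spaces that embed quasisymmetrically into Hilbert space, with constants depending on the modulus. Metrics of negative type have the fixed modulus $t\mapsto\sqrt t$.

\section{Covering an Arbitrary Embedding with $O(k)$ Centres}\label{sec:structure}

Macgregor and Sun \cite{MS} compare the normalised indicator vectors of $k$ clusters with $f_1,\dots,f_k$. They bound the distance of each indicator from the span of the eigenvectors, and then exchange the order of summation to control all eigenvectors at once. As a consequence, the spectral embedding of a well-clustered graph has a small $k$-means cost. In this section we show that a bound of this kind holds for every embedding of every graph.

\begin{theorem}[The Structure Theorem for Arbitrary Embeddings]\label{thm:structure}
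For every $x:V\to\R^n$, one can find in polynomial time a nonempty set $C\subseteq V$ with $|C|\le256k$ and
\[
\sum_{u\in V}\deg(u)\min_{c\in C}\norm{x_u-x_c}^2\le2^{14}\cdot\frac{\log(2k)}{\lambda_{k+1}}\cdot\En(x).
\]
\end{theorem}

We first record the summation argument of \cite{MS} for a family of vectors that need not be orthogonal. In this form it is also close to the local-to-global argument of \cite{BRS}.

\begin{lemma}\label{lem:trace}
Let $\varphi:V\to\R^n$, and define $K(u,v)=\sqrt{\deg(u)\deg(v)}\,\langle\varphi_u,\varphi_v\rangle$. Then
\[
\sum_{u\in V}\deg(u)\norm{\varphi_u}^2\le k\norm{K}+\frac{\En(\varphi)}{\lambda_{k+1}},
\]
where $\norm K$ is the operator norm.
\end{lemma}
\begin{proof}
Let $g_j(u)=\sqrt{\deg(u)}\,\varphi_u(j)$, so that $K=\sum_jg_jg_j^\top$ and $\En(\varphi)=\sum_jg_j^\top\mathcal Ng_j$. Let $\widehat g_j$ be the projection of $g_j$ onto the span of $f_1,\dots,f_k$. Expanding in the eigenbasis gives $\norm{g_j-\widehat g_j}^2\le g_j^\top\mathcal Ng_j/\lambda_{k+1}$. Moreover,
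\[
\sum_j\norm{\widehat g_j}^2=\sum_{i=1}^k\sum_j\langle f_i,g_j\rangle^2=\sum_{i=1}^kf_i^\top Kf_i\le k\norm K.
\]
The left-hand side of the lemma equals $\sum_j\norm{\widehat g_j}^2+\sum_j\norm{g_j-\widehat g_j}^2$, and the claim follows.
\end{proof}

To use Lemma~\ref{lem:trace}, we need a map $\varphi$ of low energy whose Gram matrix has a small norm. The next lemma makes distant points almost orthogonal, where every vertex has its own notion of distant.

\begin{lemma}\label{lem:feature}
Let $x:V\to\R^n$ and $L\ge1$, and let $r:V\to[0,\infty)$ satisfy $|r(u)-r(v)|\le\norm{x_u-x_v}$ for all $u,v$. One can compute $\varphi:V\to\R^n$ such that, for all $u,v$:
\begin{enumerate}
\item $r(u)^2/8\le\norm{\varphi_u}^2\le r(u)^2$;
\item $\norm{\varphi_u-\varphi_v}^2\le8L\norm{x_u-x_v}^2$;
\item if $r(u)>0$, then $0\le\langle\varphi_u,\varphi_v\rangle\le\norm{\varphi_u}\norm{\varphi_v}\exp\big(-L\norm{x_u-x_v}^2/(4r(u)^2)\big)$.
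\end{enumerate}
\end{lemma}
\begin{proof}
For $j\in\Z$, let $b_j(s)=\max\{0,\min\{s-2^{j-1},2^{j+1}-s\}\}$. This function is $1$-Lipschitz, is at most $2^j$, and vanishes outside $(2^{j-1},2^{j+1})$. If $2^j\le s<2^{j+1}$, then only $b_j(s)$ and $b_{j+1}(s)$ can be nonzero, and their sum $\min\{2s-3\cdot2^{j-1},2^j\}$ lies in $[s/2,s]$. Hence $s^2/8\le\sum_jb_j(s)^2\le s^2$ for all $s\ge0$.

Gaussian kernels are positive semidefinite, so there are vectors $\varphi_u$ with
\[
\langle\varphi_u,\varphi_v\rangle=\sum_jb_j(r(u))\,b_j(r(v))\,e^{-L\norm{x_u-x_v}^2/4^j}.
\]
Taking $u=v$ gives the first statement. Next, with $t=\norm{x_u-x_v}$,
\[
\norm{\varphi_u-\varphi_v}^2=\sum_j\big(b_j(r(u))-b_j(r(v))\big)^2+2\sum_jb_j(r(u))\,b_j(r(v))\big(1-e^{-Lt^2/4^j}\big).
\]
The first sum has at most four nonzero terms, each at most $t^2$. The second has at most two, each at most $Lt^2$. This proves the second statement. Finally, $b_j(r(u))\ne0$ implies $4^j<4r(u)^2$, so the third statement follows from the Cauchy--Schwarz inequality.
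\end{proof}

We choose the radii, and then the centres, by a variant of the facility location algorithm of Mettu and Plaxton \cite{MP}. The use of a sum of such radii as a proxy for the optimal cost goes back to \cite{BCIS}.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If $\En(x)=0$, then $x$ is constant and one centre suffices. Otherwise, set
\[
L=4\log(16k)\le16\log(2k),\qquad z=\frac{4L\,\En(x)}{k\lambda_{k+1}}.
\]
In this proof, balls are taken with respect to $\norm{x_u-x_v}$. Define
\[
r(u)=\min\{s>0:s^2\,\vol(B(u,s))\ge z\},\qquad Q=\sum_u\deg(u)\,r(u)^2.
\]
Since $B(u,s)\subseteq B(v,s+\norm{x_u-x_v})$, we have $|r(u)-r(v)|\le\norm{x_u-x_v}$. By the minimality of $r(u)$,
\begin{equation}\label{eq:open}
r(u)^2\cdot\vol\{v:\norm{x_u-x_v}<r(u)\}\le z.
\end{equation}

We first bound $Q$. Take $\varphi$ from Lemma~\ref{lem:feature} and $K$ as in Lemma~\ref{lem:trace}. Write $K=K_1+K_2$, where $K_1$ keeps the entries with $\norm{x_u-x_v}<\min\{r(u),r(v)\}$ and $K_2$ keeps the others. Both matrices are symmetric with nonnegative entries.

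For an entry kept in $K_1$ we have $r(v)\le2r(u)$, and hence $\langle\varphi_u,\varphi_v\rangle\le2r(u)^2$. By \eqref{eq:open}, $\sum_vK_1(u,v)\sqrt{\deg(v)}\le2z\sqrt{\deg(u)}$ for every $u$. Schur's test gives $\norm{K_1}\le2z$.

For an entry kept in $K_2$, we apply the third statement of Lemma~\ref{lem:feature} at the endpoint with the smaller radius. As $e^{-L/4}=1/(16k)$,
\[
K_2(u,v)\le\frac1{16k}\cdot\sqrt{\deg(u)}\,r(u)\cdot\sqrt{\deg(v)}\,r(v),
\]
and so $\norm{K_2}\le Q/(16k)$. Lemma~\ref{lem:trace} now gives
\[
\frac Q8\le2kz+\frac Q{16}+\frac{8L\,\En(x)}{\lambda_{k+1}}=4kz+\frac Q{16}.
\]
Therefore $Q\le64kz\le2^{12}\alpha^2\En(x)$.

Next we choose the centres. Scan the vertices in nondecreasing order of $r$, and add $u$ to $C$ if $\norm{x_u-x_c}>2r(u)$ for every $c$ already in $C$. Once a vertex $u$ has been scanned, it is within distance $2r(u)$ of $C$. The cost in the theorem is thus at most $4Q\le2^{14}\alpha^2\En(x)$.

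It remains to count the centres. The balls $B(c,r(c))$ with $c\in C$ are pairwise disjoint by construction. Every $v\in B(c,r(c))$ satisfies $r(v)>r(c)/2$. Indeed, otherwise $v$ was scanned before $c$, so an earlier centre lies within distance $r(c)+2r(v)\le2r(c)$ of $c$, and $c$ would not have been added. Each of these balls therefore contributes at least $z/4$ to $Q$, which gives $|C|\le4Q/z\le256k$.
\end{proof}

Three features of Theorem~\ref{thm:structure} matter below. First, it involves $\lambda_{k+1}$ alone, so $G$ need not have well-defined clusters. Secondly, $x$ is arbitrary, and may be the solution of a semidefinite program. Thirdly, it bounds the cost of all vertices at all distance scales, whereas the covering in \cite{OGT} uses one radius and leaves out a fraction of the vertices. This is essential for general demands, which may be supported on a set of negligible volume.

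\section{Tighter Analysis of the Goemans--Linial Relaxation}\label{sec:sc}

An instance of Sparsest Cut consists of $G$ and demands $D_{uv}\ge0$ on pairs of vertices, not all zero. Let $D(d)=\sum_{\{u,v\}}D_{uv}\,d(u,v)$. The task is to minimise $\Phi(S)=W(\delta_S)/D(\delta_S)$. For $D_{uv}=\deg(u)\deg(v)/\vol(V)$, the optimum is within a factor of two of the conductance of $G$. The Goemans--Linial relaxation is
\[
\SDP\triangleq\min\{W(d):d\text{ is a semimetric of negative type},\ D(d)=1\}\le\min_S\Phi(S).
\]
We round a solution $d(u,v)=\norm{x_u-x_v}^2$ in three steps:
\begin{enumerate}
\item apply Theorem~\ref{thm:structure} to $x$, and obtain the centres $C$;
\item construct a map $\psi$ that separates the pairs whose distance is small compared with their distance to $C$, and a map $h$ that separates all other pairs;
\item apply Lemma~\ref{lem:llr} to $h$ and to the scaled concatenation of $\psi$ and $h$, and return the best listed cut.
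\end{enumerate}

\begin{theorem}\label{thm:sc}
The following statements hold, where $c_0$ is a universal constant and all algorithms run in polynomial time.
\begin{enumerate}
\item For every semimetric $d$ of negative type on $V$, one can compute an explicit $\ell_1$ semimetric $\rho$ with $\rho\ge d$ on all pairs and $W(\rho)=O(\alpha)\cdot W(d)$.
\item For all demands, one can find a set $S$ with
\[
\Phi(S)=O\left(\sqrt{\frac{\log(2k)}{\lambda_{k+1}}}\right)\cdot\SDP.
\]
\item If $\sum_vD_{uv}\le\deg(u)$ for every $u$, and $\lambda_{k+1}\ge c_0\log(2k)\cdot\SDP$, then one can find a set $S$ with $\Phi(S)=O\big(\sqrt{\log(2k)}\big)\cdot\SDP$.
\end{enumerate}
\end{theorem}

The eigenvalue in Theorem~\ref{thm:sc} belongs to $G$ and does not depend on the demands. Section~\ref{sec:tight} shows that the factor $\sqrt{\log(2k)}$ in the second statement cannot be improved. The third statement applies to conductance, and lowers the factor $\log^{2.5}k$ in the hypothesis of \cite{OGT} to $\log k$.

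\subsection{Properties of the Two Embeddings}

Fix a semimetric $d(u,v)=\norm{x_u-x_v}^2$ of negative type and a set $C\subseteq V$ of size $m\ge1$, and write $R(u)=d(u,C)$. The first map is a vector form of the squaring step in the proof of Cheeger's inequality.

\begin{lemma}\label{lem:near}
One can compute $\psi:V\to\R^n$ such that $\norm{\psi_u-\psi_v}\ge\frac15\min\{d(u,v),R(u)\}$ for all $u,v$, and
\[
\sum_{\{u,v\}\in E}w_{uv}\norm{\psi_u-\psi_v}\le5\Big(W(d)\sum_u\deg(u)R(u)\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:feature} with $L=1$ and $r(u)=\sqrt{R(u)}=\min_{c\in C}\norm{x_u-x_c}$, and set $\psi_u=r(u)\varphi_u$.

For the lower bound we may assume $R(u)>0$. The distance $\norm{\psi_u-\psi_v}$ is at least the distance from $\psi_u$ to the span of $\varphi_v$. The first and third statements of Lemma~\ref{lem:feature} therefore give
\[
\norm{\psi_u-\psi_v}^2\ge\frac{R(u)^2}{8}\Big(1-e^{-d(u,v)/(2R(u))}\Big)
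\ge\frac{R(u)\min\{R(u),d(u,v)\}}{24},
\]
where we used $1-e^{-t/2}\ge\frac13\min\{1,t\}$. This implies the first claim.

For the upper bound,
\[
\norm{\psi_u-\psi_v}\le r(u)\norm{\varphi_u-\varphi_v}+|r(u)-r(v)|\norm{\varphi_v}\le3\,(r(u)+r(v))\sqrt{d(u,v)}.
\]
We sum over the edges, and apply the Cauchy--Schwarz inequality together with $\sum_{\{u,v\}\in E}w_{uv}(r(u)+r(v))^2\le2\sum_u\deg(u)R(u)$.
\end{proof}

For the second map we need zero sets whose quality depends on the number of centres in a ball, rather than on the number of vertices. Let $\nu(u,s)=\max\{1,|C\cap B(u,s)|\}$, where balls are now taken with respect to $d$.

\begin{lemma}\label{lem:zero}
There is a universal constant $\epsilon\in(0,1/8]$ with the following property. For $\tau>0$, let
\[
g_\tau(u)\triangleq\log\frac{\nu(u,\tau/\epsilon)}{\nu(u,\epsilon\tau)}.
\]
There is a random set $Z_\tau\subseteq V$ such that, whenever $d(u,v)\ge\tau$ and $R(u)\le\epsilon\tau$, with probability at least $p$ we have $v\in Z_\tau$ and $d(u,Z_\tau)\ge\epsilon\tau/\sqrt{1+g_\tau(u)}$.
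\end{lemma}
\begin{proof}
Let $\epsilon=\min\{1/8,\beta/2,1/(\kappa\beta)\}$ and $\eta=\beta\tau/(5\sqrt{1+\log m})$. Add $n$ copies of every centre to $V$, and increase the distance between any two distinct points by $\eta$. The result $d'$ is a metric. It has negative type, since the increase amounts to appending orthogonal vectors of squared length $\eta/2$. Apply Lemma~\ref{lem:cnr} to $d'$, and obtain $Z_\tau$ from its random set by replacing every copy with its original.

Take $u,v$ as in the statement, so that $d'(u,v)\ge\tau$. The $d'$-ball of radius $\beta\tau$ around $u$ contains all copies of the centres in $B(u,\epsilon\tau)$, and there is at least one such centre. It thus has at least $n\,\nu(u,\epsilon\tau)$ points. The $d'$-ball of radius $\kappa\beta\tau$ has at most $2n\,\nu(u,\tau/\epsilon)$ points. Hence, with probability at least $p$, we have $v\in Z_\tau$ and
\[
d(u,Z_\tau)\ge\frac{\beta\tau}{\sqrt{2(1+g_\tau(u))}}-\eta\ge\frac{\beta\tau}{2\sqrt{1+g_\tau(u)}},
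\]
where the last step uses $g_\tau(u)\le\log m$.
\end{proof}

We now combine the scales. As in measured descent \cite{KLMN} and its use in \cite{ALN,CNR}, each scale is weighted by its local growth, and the scales with little growth are handled by Bourgain's random subsets \cite{Bou}.

\begin{lemma}\label{lem:far}
Let $A=2/\epsilon$. One can compute $h:V\to\R^n$ such that
\begin{enumerate}
\item $\norm{h_u-h_v}=O\big(\sqrt{\log(2m)}\big)\cdot d(u,v)$ for all $u,v$;
\item $\norm{h_u-h_v}\ge d(u,v)$ whenever $d(u,v)\ge A\cdot R(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
After squaring, both conditions are linear in the Gram matrix of $h$. It is therefore enough to show that such a map into some Hilbert space exists, since a semidefinite program then finds one.

For $\tau\in\{2^j:j\in\Z\}$, define
\[
a_\tau(u)=\max_{y\in V}\sqrt{g_\tau(y)}\cdot\max\Big\{0,1-\frac{2d(u,y)}{\epsilon\tau}\Big\},
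\qquad
H_\tau(u)=\min\big\{\tau,\ a_\tau(u)\min\{\tau,d(u,Z_\tau)\}\big\}.
\]
Note that $a_\tau(u)\ge\sqrt{g_\tau(u)}$, and that $H_\tau=0$ for all large $\tau$. For $1\le i\le\lfloor\log_2m\rfloor+1$, let $Y_i$ contain each centre independently with probability $2^{-i}$. Let $h_u$ be the tuple of all random variables $H_\tau(u)$ and $d(u,Y_i)$, viewed in the direct sum of the corresponding $L^2$ spaces.

We begin with the upper bound. Each $d(\cdot,Y_i)$ is $1$-Lipschitz, so these coordinates contribute $O(\log(2m))\,d(u,v)^2$ to $\norm{h_u-h_v}^2$. Since $0\le H_\tau\le\tau$, the scales $\tau<4d(u,v)/\epsilon$ contribute $O(d(u,v)^2)$ in total. Now suppose that $d(u,v)\le\epsilon\tau/4$. Any $y$ with a nonzero term in $a_\tau(u)$ or $a_\tau(v)$ satisfies $d(u,y)\le3\epsilon\tau/4$, and so
\[
g_\tau(y)\le\Gamma_\tau\triangleq\log\frac{\nu(u,2\tau/\epsilon)}{\nu(u,\epsilon\tau/4)}.
\]
It follows that $a_\tau(u),a_\tau(v)\le\sqrt{\Gamma_\tau}$ and $|a_\tau(u)-a_\tau(v)|\le2\sqrt{\Gamma_\tau}\,d(u,v)/(\epsilon\tau)$. Consequently,
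\[
|H_\tau(u)-H_\tau(v)|\le(1+2/\epsilon)\sqrt{\Gamma_\tau}\,d(u,v).
\]
The function $\log\nu(u,\cdot)$ is nondecreasing with values in $[0,\log m]$. By telescoping, $\sum_\tau\Gamma_\tau\le\lceil\log_2(8/\epsilon^2)\rceil\log m$, which proves the first statement.

For the lower bound, let $d(u,v)\ge A\cdot R(u)$ and $d(u,v)>0$. Choose the scale with $\tau\le d(u,v)<2\tau$, so that $R(u)\le\epsilon\tau$.

\textbf{Case 1: $g_\tau(u)\ge1$.} On the event of Lemma~\ref{lem:zero}, we have $H_\tau(v)=0$ and $H_\tau(u)\ge\epsilon\tau/\sqrt2$. This event has probability at least $p$.

\textbf{Case 2: $g_\tau(u)<1$.} Let $q=|C\cap B(u,\epsilon\tau)|\ge1$, and choose $i$ with $2^{i-1}\le q<2^i$. The ball $B(v,\tau/2)$ is disjoint from $B(u,\epsilon\tau)$. It is contained in $B(u,\tau/\epsilon)$, and so has at most $eq$ centres. With probability at least $(1-e^{-1/2})\cdot4^{-e}$, the set $Y_i$ meets $B(u,\epsilon\tau)$ and misses $B(v,\tau/2)$. In that event $d(v,Y_i)-d(u,Y_i)\ge\tau/4$.

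In both cases $\norm{h_u-h_v}=\Omega(d(u,v))$. Multiplying $h$ by a universal constant completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sc}}

The map $h$ pays for the number of centres, and the map $\psi$ pays the square root of their cost. Theorem~\ref{thm:structure} bounds both losses by $O(\alpha)$, and the two losses are added rather than multiplied.

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Let $C$ be given by Theorem~\ref{thm:structure}. Then $m\le256k$ and
\begin{equation}\label{eq:cost}
\sum_u\deg(u)R(u)\le2^{14}\alpha^2\,W(d).
\end{equation}
Set $F_u=(5A\psi_u,h_u)$. If $d(u,v)\ge A\cdot R(u)$, then $\norm{F_u-F_v}\ge d(u,v)$ by Lemma~\ref{lem:far}. Otherwise Lemma~\ref{lem:near} gives $\norm{F_u-F_v}\ge A\min\{d(u,v),R(u)\}\ge d(u,v)$. The same two lemmas and \eqref{eq:cost} show that
\[
\sum_{\{u,v\}\in E}w_{uv}\norm{F_u-F_v}=O\big(\alpha+\sqrt{\log(2m)}\big)\cdot W(d)=O(\alpha)\cdot W(d).
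\]
Lemma~\ref{lem:llr} now yields the first statement.

For the second statement, take an optimal $d$. Then $D(\rho)\ge D(d)=1$, and we apply \eqref{eq:avg} to the forms $W$ and $D$.

For the third statement, take an optimal $d$ again and let $c_0=2^{15}A$. By \eqref{eq:cost}, the pairs with $d(u,v)<A\min\{R(u),R(v)\}$ contribute at most
\[
A\sum_uR(u)\sum_vD_{uv}\le2^{14}A\alpha^2\cdot\SDP\le\frac12
\]
to $D(d)=1$. On all other pairs $\norm{h_u-h_v}\ge d(u,v)$. Applying Lemma~\ref{lem:llr} to $h$ alone gives $\rho$ with $D(\rho)\ge1/2$ and $W(\rho)=O\big(\sqrt{\log(2k)}\big)\cdot\SDP$, and \eqref{eq:avg} finishes the proof.
\end{proof}

\subsection{A Matching Lower Bound}\label{sec:tight}

Naor and Young \cite{NY} proved that, for every $k\ge2$, some instance with $k$ vertices satisfies $\min_S\Phi(S)=\Omega(\sqrt{\log k})\cdot\SDP$. Their bound carries over to arbitrarily large graphs of threshold rank $k$.

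\begin{lemma}\label{lem:tight}
For all $n>k\ge2$, there is an instance with $n$ vertices such that $\lambda_{k+1}\ge1$ and $\min_S\Phi(S)=\Omega(\sqrt{\log k})\cdot\SDP$.
\end{lemma}
\begin{proof}
Start from the instance of \cite{NY} with $k$ vertices. After a small perturbation, its graph is connected and has rational weights. Attach $n-k$ pendant vertices with no demands. Neither $\min_S\Phi(S)$ nor $\SDP$ changes, because a pendant vertex can be placed together with its neighbour at no cost. The pendant vertices form an independent set, so $g^\top\mathcal Ng=\norm g^2$ on the $(n-k)$-dimensional space of vectors supported on them. The Courant--Fischer theorem gives $\lambda_{k+1}\ge1$.
\end{proof}

Hence, for any fixed $\lambda\in(0,1]$, the largest integrality gap over graphs with $\lambda_{k+1}\ge\lambda$ is $\Theta(\sqrt{\log k})$. Assuming an eigen-gap does not help. Indeed, if each of the $k$ original vertices receives a sufficiently heavy pendant edge, the graph splits into $k$ clusters of arbitrarily small conductance.

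\section{Beyond Sparsest Cut}\label{sec:beyond}

Divide-and-conquer algorithms call Sparsest Cut on induced subgraphs, and the threshold rank of an induced subgraph can be much larger than that of $G$. The ratio in Theorem~\ref{thm:sc} therefore cannot be used as a black box. In this section we work only with semimetrics on the whole of $V$, which avoids the difficulty.

\subsection{Hierarchical Clustering}

For a rooted binary tree $T$ with leaf set $V$, let $s_T(u,v)$ be the number of leaves below the lowest common ancestor of $u$ and $v$. Dasgupta's cost \cite{Das} of $T$ is $\sum_{\{u,v\}\in E}w_{uv}\,s_T(u,v)$, and we denote its minimum by $\OPT$. Equivalently, splitting a set $U$ into $S$ and $U\setminus S$ costs $|U|\cdot w(S,U\setminus S)$.

\begin{theorem}\label{thm:hc}
A tree of cost $O\big(\sqrt{\log(2k)/\lambda_{k+1}}\big)\cdot\OPT$ can be found in polynomial time.
\end{theorem}
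\begin{proof}
We use spreading constraints as in \cite{CC}. For $t=2,4,\dots,2^{\lceil\log_2n\rceil}$, let $d_t$ minimise $W(d)$ over the semimetrics of negative type with
\[
d\le1\qquad\text{and}\qquad\sum_{v\ne u}(1-d(u,v))\le t/4\quad\text{for all }u.
\]
Let $T^*$ be an optimal tree. The function that is $1$ on the pairs of distinct vertices with $s_{T^*}(u,v)>t/4$, and $0$ elsewhere, is the semimetric of a partition and is feasible. Hence
\begin{equation}\label{eq:levels}
\sum_tt\,W(d_t)\le\sum_{\{u,v\}\in E}w_{uv}\sum_{t<4s_{T^*}(u,v)}t\le8\cdot\OPT.
\end{equation}
Let $\rho_t\ge d_t$ be given by the first statement of Theorem~\ref{thm:sc}. We write $W_U(\rho_t)$ for the contribution to $W(\rho_t)$ of the edges inside $U$.

We build the tree from the root. Consider a set $U$ with $|U|\ge2$, and say that it has \emph{class} $t$ if $t/2<|U|\le t$. Since $t/2\le|U|-1$,
\[
\sum_{\{u,v\}\subseteq U}\rho_t(u,v)\ge\frac{|U|}2\Big(|U|-1-\frac t4\Big)\ge\frac{|U|^2}8.
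\]
By \eqref{eq:avg}, a listed cut of $\rho_t$ splits $U$ into nonempty sets $S$ and $U\setminus S$ with
\[
\frac{w(S,U\setminus S)}{|S|\,|U\setminus S|}\le\frac{8\,W_U(\rho_t)}{|U|^2}.
\]
We make this split and recurse on both sides. Naming the sides so that $|S|\le|U|/2$, the split costs at most $8|S|\,W_U(\rho_t)$.

The smaller side always leaves class $t$. The sets of class $t$ therefore form chains $U_1\supset U_2\supset\cdots$ whose largest members are disjoint. The smaller sides split off along one chain are disjoint subsets of $U_1$, so the chain costs at most $8t\,W_{U_1}(\rho_t)$. The total cost of class $t$ is thus at most $8t\,W(\rho_t)=O(\alpha)\cdot t\,W(d_t)$. Summing over $t$ and using \eqref{eq:levels} proves the theorem.
\end{proof}

Compared with \cite{MaS}, Theorem~\ref{thm:hc} reduces the dependence on $k$ from $k^{22}$ to $\sqrt{\log k}$, and removes the assumption on $\lambda_k$. Since $\lambda_n\ge1$ in every graph, a better dependence on $k$ would improve the $O(\sqrt{\log n})$ ratio for general graphs.

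\subsection{Approximating Cuts by Trees}

A \emph{labelled tree} is a rooted tree $T$ with leaf set $V$, in which every node $a$ has a label $\ell(a)\in V$ and every leaf is its own label. Let $V_a$ be the set of leaves below $a$, and let $a^+$ be the parent of $a$. We give the edge $\{a,a^+\}$ the capacity $w(V_a,V\setminus V_a)$, and define
\[
W_T(d)\triangleq\sum_{a\ne\mathrm{root}}w(V_a,V\setminus V_a)\cdot d\big(\ell(a),\ell(a^+)\big).
\]
Let $\cut_T(S)$ be the least capacity of a set of tree edges that separates $S$ from $V\setminus S$. Then
\begin{equation}\label{eq:sandwich}
w(S,V\setminus S)\le\cut_T(S)\le W_T(\delta_S).
\end{equation}
The first inequality holds because the capacity of a tree edge is the total weight of the graph edges whose tree paths use it. The second follows by removing the tree edges whose two labels are separated by $S$.

The next lemma adapts the construction of Fakcharoenphol, Rao and Talwar \cite{FRT}. As in \cite{EGKRTT}, the balls are grown only around a given set of vertices.

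\begin{lemma}\label{lem:frt}
There is a universal constant $c_1$ such that, for every semimetric $d$ of negative type, a labelled tree with $W_T(d)\le c_1\alpha^2\,W(d)$ can be found in expected polynomial time.
\end{lemma}
\begin{proof}
We may assume that $d$ is not identically zero. Take $C$, $m$ and $R$ as in \eqref{eq:cost}. Order $C$ uniformly at random, choose $\theta\in[0,1)$ uniformly and independently, and set $s_i=2^{i+\theta}$ for $i_0\le i\le i_1$. Here $2^{i_1}$ is at least the diameter, and $2^{i_0+1}$ is at most the least positive distance. If $R(u)\le s_i$, let $\pi_i(u)$ be the first centre within distance $s_i$ of $u$.

The nodes at level $i$ are the classes of vertices $u$ with $R(u)\le s_i$ that share the sequence $\pi_i(u),\dots,\pi_{i_1}(u)$. Such a class has label $\pi_i(u)$, and its parent is the class at level $i+1$ that contains it. Level $i_1$ has a single class, which is the root. Each vertex $u$ is attached as a leaf to the lowest class containing it. The label of this class is within distance $2R(u)$ of $u$: at level $i_0$ the distance is zero, and at a level $i>i_0$ we have $s_{i-1}<R(u)$. The leaf edges therefore contribute at most $2\sum_u\deg(u)R(u)$ to $W_T(d)$.

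The labels of a class at level $i$ and of its parent are at distance at most $3s_i$. Fix an edge $\{u,v\}\in E$, and let $i$ be the highest level at which some class contains exactly one of $u$ and $v$, if such a level exists. The edge is counted in at most two classes on each level up to $i$. Its contribution to the non-leaf terms of $W_T(d)$ is thus at most $12s_iw_{uv}$. Moreover, $u$ and $v$ share a class at level $i+1$. Hence the first centre within distance $s_i$ of $\{u,v\}$ is within distance $s_i$ of exactly one of them.

Sort the centres by their distance to $\{u,v\}$. For the $j$-th centre to play this role, $s_i$ must lie in an interval $I_j$ of length at most $d(u,v)$. This centre must also precede the $j-1$ closer ones in the random order, which has probability $1/j$. For any interval $I$, the expectation of $\sum_is_i\mathbf 1[s_i\in I]$ is at most $|I|/\log2$. So the expected contribution of the edge is at most $(12/\log2)\,w_{uv}\,d(u,v)\sum_{j\le m}1/j$. By \eqref{eq:cost},
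\[
\mathbb E\,[W_T(d)]\le O(\log(2m))\cdot W(d)+2\sum_u\deg(u)R(u)=O(\alpha^2)\cdot W(d).
\]
We sample until $W_T(d)$ is at most twice this bound.
\end{proof}

R\"acke \cite{Rac} passes from one tree for each metric to a family of trees that serves all cuts. Lemma~\ref{lem:frt} covers only semimetrics of negative type, but these include all cuts and form a tractable convex cone. We make the same passage with the ellipsoid method, in the spirit of \cite{CV}.

\begin{theorem}\label{thm:trees}
In expected polynomial time, one can compute a family $\mathcal T$ of labelled trees such that every semimetric $d$ of negative type satisfies
\[
\min_{T\in\mathcal T}W_T(d)=O\left(\frac{\log(2k)}{\lambda_{k+1}}\right)\cdot W(d).
\]
Consequently, Minimum Bisection, with exact balance, and Multicut can be approximated within $O(\log(2k)/\lambda_{k+1})$ in expected polynomial time.
\end{theorem}
\begin{proof}
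Let $N=\binom n2$, and let $\mathcal K\subseteq\R^N$ be the set of semimetrics of negative type with $W(d)\le1$. This set is convex and has a polynomial-time separation oracle. As $G$ is connected, all distances in $\mathcal K$ are at most $1/\min_ew_e$. Also, $\mathcal K$ contains a ball around a multiple of the uniform metric, whose radius is at least exponentially small in a polynomial of the input size.

Run the ellipsoid method from a ball containing $\mathcal K$. If the current centre $d$ lies outside $\mathcal K$, cut with a separating halfspace. Otherwise, compute $T$ by Lemma~\ref{lem:frt}, add it to $\mathcal T$, and keep the halfspace $\{d':W_T(d')\ge W_T(d)\}$. The form $W_T$ is nonzero by \eqref{eq:sandwich}. After polynomially many steps the volume of the ellipsoid is less than $2^{-N}$ times that of $\mathcal K$, and we stop.

Suppose that some $d^*\in\mathcal K$ has $W_T(d^*)>2c_1\alpha^2$ for all $T\in\mathcal T$. The set $(d^*+\mathcal K)/2$ is contained in $\mathcal K$. On this set every $W_T$ with $T\in\mathcal T$ exceeds $c_1\alpha^2$, because $W_T\ge0$ on $\mathcal K$. No point of the set is therefore ever cut off. Its volume is $2^{-N}$ times that of $\mathcal K$, which is a contradiction. The first claim follows by scaling.

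For Minimum Bisection, dynamic programming finds in each $T\in\mathcal T$ a set $S$ of size $\lfloor n/2\rfloor$ that minimises $\cut_T(S)$. We return the best of these sets. Applying the first claim to the semimetric of an optimal bisection, and using \eqref{eq:sandwich}, gives the stated ratio.

For Multicut, let $d$ be the semimetric of an optimal partition separating the given pairs. In any $T$, the edges whose labels lie in different parts form a multicut of capacity $W_T(d)$. Multicut on trees has a polynomial-time $2$-approximation \cite{GVY}. A multicut of $T$ induces a partition of $V$ that separates the same pairs and whose weight in $G$ is no larger. The best partition obtained from the trees of $\mathcal T$ therefore has the stated ratio.
\end{proof}

\section{Future Work}

Our bound on the integrality gap is tight when $\lambda_{k+1}$ is a constant. We have not shown that $\sqrt{\log(2k)/\lambda_{k+1}}$ is the right order when $k$ grows and $\lambda_{k+1}$ tends to zero simultaneously. Our lower bound also uses general demands, and the exact dependence on $k$ for uniform demands is not determined here. On the algorithmic side, the methods above solve semidefinite programs and have large constants. It would be useful to reach the same ratios in nearly-linear time, particularly for hierarchical clustering. Finally, Theorem~\ref{thm:structure} applies to any vector solution, and we ask whether it leads to comparable polynomial-time guarantees for Unique Games and other constraint satisfaction problems.

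\end{document}
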